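\documentclass[11pt]{article}
\usepackage{a4wide,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\ve}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}_2(\Z)}
\newcommand{\proof}{\noindent{\em Proof. }}
\newcommand{\qed}{\hfill$\spadesuit$\medskip}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\ }
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{The multiplicative Duffin--Schaeffer problem\\ on curves and manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
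\maketitle

\begin{abstract}
Let $\cD_n(\psi)$ be the set of points of $\R^n$ that are multiplicatively $\psi$--approximable by reduced fractions, where $\psi$ is an arbitrary function. The Duffin--Schaeffer criterion for the Lebesgue measure of $\cD_n(\psi)$ was found by Fr\"uhwirth and Hauke. We prove that the same zero--full law holds on every smooth non-degenerate planar curve, and that its divergence half holds on every smooth non-degenerate manifold in any dimension. A zero--full law of Duffin--Schaeffer type is also obtained for weighted approximation on curves with sufficiently unequal weights. The main tool is an estimate for bilinear forms in rapidly oscillating non-linear functions of Kloosterman fractions.
\end{abstract}

\section{Introduction}

\subsection{Background: multiplicative approximation by reduced fractions}

Let $n\ge2$ and let $\psi:\N\to[0,\frac12]$ be any function. Write $\cS^*_n(\psi)$ for the set of $\y\in\R^n$ such that $\prod_i\|qy_i\|<\psi(q)$ for infinitely many $q\in\N$, where $\|\cdot\|$ is the distance to the nearest integer. The starting point of the metric theory is a theorem of Gallagher \cite{Gal}.

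\medskip\noindent{\bf Theorem G (1962).} {\em If $\psi$ is non-increasing, then $\cS^*_n(\psi)$ has zero or full Lebesgue measure according as $\sum\psi(q)(\log q)^{n-1}$ converges or diverges.}\medskip

In the Duffin--Schaeffer form of the problem, $\psi$ is arbitrary and every fraction has to be in lowest terms. Put
$$
\|qy\|':=\min\{|qy-p|:p\in\Z,\ (p,q)=1\},
$$
and let $\cD_n(\psi)$ be the set of $\y\in\R^n$ such that $\prod_i\|qy_i\|'<\psi(q)$ for infinitely many $q$. The quantity $\|qy\|'$ is typically of size $q/\varphi(q)$, which is unbounded. The relevant series is therefore
$$
\Sigma_n(\psi):=\sum_{q=1}^\infty\psi(q)\Big(\frac{\varphi(q)}q\Big)^{n}\Big(\log\frac{q}{\varphi(q)\psi(q)}\Big)^{n-1},
$$
where terms with $\psi(q)=0$ are omitted. Building on the solution of the original Duffin--Schaeffer conjecture by Koukoulopoulos and Maynard \cite{KoM}, Fr\"uhwirth and Hauke \cite{FH} proved the following corrected form of a conjecture of Beresnevich, Haynes and Velani \cite[Conjecture~2]{BHV}.

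\medskip\noindent{\bf Theorem FH (2024).} {\em The set $\cD_n(\psi)$ has zero or full Lebesgue measure according as $\Sigma_n(\psi)$ converges or diverges.}\medskip

Removing monotonicity from Theorem G itself is a different problem, governed by a different series. It was recently solved by Hauke-Treuer and Ram\'irez \cite{HR}.

\subsection{Multiplicative approximation restricted to manifolds}

Smooth will mean $C^\infty$. A smooth submanifold $\cM$ of $\R^n$ is {\em non-degenerate} if at almost every point the partial derivatives, of all positive orders, of a local parameterization span $\R^n$. For a planar curve this says that the curvature is non-zero almost everywhere. We write $|\cdot|_\cM$ for the induced Lebesgue measure.

Kleinbock and Margulis \cite{KM} showed that $|\cM\cap\cS_n^*(\psi)|_\cM=0$ when $\psi(q)=q^{-v}$ with $v>1$. Beresnevich and Velani \cite{BV} then called for a theory on $\cM$ as complete as the one in $\R^n$. Their Problem S2 asks for the weakest condition on $\psi$ that gives measure zero.

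For monotonic $\psi$, the convergence half of Theorem G was established on rational quadrics in \cite{BV}, on planar curves in \cite{BL}, and on all non-degenerate manifolds in \cite{BDY,CSTY}. The divergence half was established by Chow and Yu \cite{CY} on hypersurfaces of non-zero Gaussian curvature with $n\ge5$, and very recently by Datta and Jana \cite{DJ} on planar curves. The proof in \cite{DJ} uses homogeneous dynamics and treats all denominators of a given size together, so monotonicity is essential to it. We know of no divergence theorem for arbitrary $\psi$ on any non-degenerate curve. This leads to the following problem.

\medskip\noindent{\bf Problem DS\,:} Does Theorem FH remain true when $\R^n$ is replaced by a non-degenerate manifold?

\subsection{Statement of results}

Our first result settles the divergence half of Problem DS for smooth manifolds.

\begin{theorem}\label{t1}
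Let $\cM$ be a smooth non-degenerate manifold in $\R^n$ and let $\psi:\N\to[0,\frac12]$ be arbitrary. Then
$$
|\cM\cap\cD_n(\psi)|_\cM=\mbox{\sc Full}\qquad\text{if}\qquad\Sigma_n(\psi)=\infty .
$$
\end{theorem}

For planar curves we obtain both halves.

\begin{theorem}\label{t2}
Let $\cC$ be a smooth non-degenerate planar curve and let $\psi:\N\to[0,\frac12]$ be arbitrary. Then
$$
|\cC\cap\cD_2(\psi)|_\cC=\begin{cases}\mbox{\sc Zero}&\text{if }\ \Sigma_2(\psi)<\infty,\\ \mbox{\sc Full}&\text{if }\ \Sigma_2(\psi)=\infty.\end{cases}
$$
\end{theorem}

The method also applies to weighted simultaneous approximation, provided that one weight dominates.

\begin{theorem}\label{t3}
Let $m\ge1$. Let $y_0(x)=x$, and let $y_1,\dots,y_m$ be analytic functions on an interval, no non-trivial linear combination of which is a polynomial. Let $v_0+\dots+v_m=1$, where $v_1,\dots,v_m$ are positive and sufficiently small in terms of $m$. Then for any $\Psi:\N\to[0,1]$, the set of $x$ such that
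$$
\frac{\varphi(q)}{q}\,\|qy_i(x)\|'<\Psi(q)^{v_i}\qquad(0\le i\le m)
$$
for infinitely many $q$ has zero or full measure according as $\sum\Psi(q)$ converges or diverges.
\end{theorem}

\noindent{\em Remark.} If $\psi$ is non-increasing and $\sum\psi(q)(\log q)^{n-1}=\infty$, then $\Sigma_n(\min\{\psi,\frac1{2q}\})=\infty$ by partial summation. Since $\cD_n(\psi)\subset\cS_n^*(\psi)$, Theorem \ref{t1} contains the divergence half of Theorem G on all smooth non-degenerate manifolds. Taking $\cM=\R^n$ gives a proof of the divergence half of Theorem FH that does not use \cite{KoM}.

\medskip

The proof of Theorem \ref{t1} keeps only those boxes in the hyperbolic region that are far thinner in one coordinate than in the others. These carry a positive proportion of the volume; a restriction to a narrow range of shapes also appears in \cite{CYa,DJ}. We choose the thin coordinate so that no linear combination of the others is a polynomial in it. Overlaps between two denominators can then be estimated individually, except when $\psi(q)$ is close to $1/q$. In that range we average over both denominators, using the amplification method of Duke, Friedlander and Iwaniec \cite{DFI}. Denominators with a large common factor are handled by GCD sums, following an idea of \cite{HR}.

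\section{Preliminaries}

We put $m:=n-1$, $\rho_q:=\varphi(q)/q$ and $e(t):=e^{2\pi it}$. Vectors carry the supremum norm, $\ell$ denotes a prime, and $\bar v/u$ means that $\bar v\in[0,u)$ is the inverse of $v$ modulo $u$. Implied constants may depend on $n$ and on the curve.

\subsection{Reduction to regular curves}

Let $I_0$ be a compact interval of length at most $1$, and let $\y=(y_0,\dots,y_m)=(x,\f(x))$ be a smooth curve over $I_0$. We call it {\em $R$--regular} if the functions
$$
f_1',\dots,f_m'\qquad\text{and}\qquad W_r:=\det\big(\f^{(r)},\dots,\f^{(r+m-1)}\big)\quad(3\le r\le R)
$$
have no zeros on $I_0$. For example, $(x,x^2)$ is not regular, but $(x,\sqrt x)$ is.

\begin{lemma}\label{l1}
Let $R\ge3$, and let $E\subset\R^n$ be a Borel set invariant under permutations of the coordinates. If $E$ contains almost every point of every $R$--regular curve, then it contains almost every point of every smooth non-degenerate manifold.
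\end{lemma}

\proof First let $t\mapsto\y(t)$ be a smooth curve that is non-degenerate at every point. A smooth function has only countably many zeros of finite order, so we may discard the zeros of the $y_i'$. Each $y_i$ can then be used as the parameter $x$, giving determinants $W_{i,r}$. Discard their zeros of finite order too. It suffices to show that at each remaining point there is an $i$ with $W_{i,r}\ne0$ for all $r$.

Suppose not. Then for each $i$ some $W_{i,r}$ vanishes to infinite order. Let $Y_j$ be the formal Taylor series of $y_j$ at the point. Formal power series with zero Wronskian are linearly dependent, so for each $i$ there is a polynomial $P_i$ with
$$
P_i(Y_i)=\sum_{j\ne i}c_{ij}Y_j,\qquad c_{ij}\text{ not all zero}.
$$
By non-degeneracy $1,Y_0,\dots,Y_m$ are linearly independent, so $\deg P_i\ge2$. Thus a power of each $Y_i$ is a combination of monomials of lower total degree, and the algebra $\R[Y_0,\dots,Y_m]$ is finite dimensional. This is impossible, because the powers of a non-constant series are linearly independent.

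The general case follows by fibering, as in \cite{Ber,CSTY}. Let $\y(\mathbf u)$, $\mathbf u\in\R^d$, be a parameterization whose derivatives of orders $1,\dots,l$ span $\R^n$ at $\mathbf u_0$. Put $\mathbf c(t)=(t^{e_1},\dots,t^{e_d})$ with $e_i=(l+1)^d+(l+1)^{i-1}$. Under this substitution the monomials of degree at most $l$ become distinct powers of $t$, all lower than those arising from monomials of higher degree. So $t\mapsto\y(\mathbf u+\mathbf c(t))$ is non-degenerate at $(\mathbf u,t)=(\mathbf u_0,0)$, and hence at all nearby $(\mathbf u,t)$. By the case of curves and Fubini's theorem, $\y(\mathbf u)\in E$ for almost all $\mathbf u$ near $\mathbf u_0$. \qed

\subsection{Rational points close to a curve}

Let the curve be $R$--regular, $2\le r<R$ and $\xi\in\R^m\setminus\{0\}$. Since $W_{r+1}\neq 0$, we can split $I_0$ into $O(1)$ intervals, on each of which some derivative of $\xi\cdot\f^{(r)}$ of order between $1$ and $m$ has size $\gg|\xi|$. The standard sublevel estimate shows that for all $b\in\R$ and $\lambda>0$
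\begin{equation}\label{sub}
\{x\in I_0:|\xi\cdot\f^{(r)}(x)-b|\le\lambda|\xi|\}\ \text{ is a union of $O(1)$ intervals of length }O(\lambda^{1/m}).
\end{equation}
For the same reason, van der Corput's lemma for integrals gives, for all intervals $J\subset I_0$,
\begin{equation}\label{decay}
\int_Je(\xi\cdot\y(x))\,dx\ll|\xi|^{-1/(n+1)}\qquad(\xi\in\R^n).
\end{equation}
We also use his derivative test \cite[Theorems 5.9, 5.13]{Tit}. If $r\ge2$, $K=2^{r-1}$, $H\ge1$ and $\lambda\le|\phi^{(r)}|\le\alpha\lambda$ on an interval of length at most $H$, then the sum over the integers in that interval satisfies
\begin{equation}\label{vdc}
\sum e(\phi(t))\ll\alpha^{2/K}H\lambda^{1/(2K-2)}+H^{1-2/K}\lambda^{-1/(2K-2)}.
\end{equation}
Write $\cN(t;\eta):=\#\{p\in\Z:|t-p|\le\eta\}$ and $\kappa_1:=1/(5m)$.

\begin{lemma}\label{l2}
Let the curve be $3$--regular. For any interval $J\subset I_0$ and real numbers $X\ge1$, $\eta_i>0$ and $b_i$,
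$$
\int_J\prod_{i=0}^m\cN(Xy_i(x)-b_i;\eta_i)\,dx=\Big(|J|+O\Big(X^{-\kappa_1}\prod_{i=1}^m(1+\eta_i^{-1})\Big)\Big)\prod_{i=0}^m2\eta_i .
$$
\end{lemma}

\proof Fix $t\in\R$ and consider the points $x_p=(p+t)/X$ in $J$. Let $\kk\in\Z^m$ with $0<|\kk|\le X^{1/4}$. Remove the set (\ref{sub}) with $\xi=\kk$, $r=2$, $b=0$, $\lambda=X^{-1/4}$, and apply (\ref{vdc}) to the rest. This gives $\sum_pe(X\kk\cdot\f(x_p))\ll X^{1-1/(4m)}$. By the Erd\H os--Tur\'an--Koksma inequality, any box $B$ in $\R^m/\Z^m$ contains $X|J||B|+O(X^{1-\kappa_1})$ of the points $X\f(x_p)$. Each factor with $i\ge1$ is $\lfloor2\eta_i\rfloor$ plus the indicator function of an arc. The lemma follows on integrating over $|t-b_0|\le\eta_0$. \qed

\subsection{Small primes and GCD sums}

For $X\ge16$ let $P(X)$ be the product of the primes up to $\log X/\log\log X$, and put $P(X)=1$ otherwise. By the estimates of Chebyshev and Mertens, uniformly for $q\le X$,
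\begin{equation}\label{sieve}
P(X)=X^{o(1)},\qquad\rho_q=X^{o(1)},\qquad\sum_{\ell\mid q,\ \ell\nmid P(X)}\frac1\ell=o(1).
\end{equation}
In particular, the integers $p$ with $(p,q,P(X))=1$ have density $(1+o(1))\rho_q$. Finally, Dyer and Harman \cite{DH} proved that for every finite $S\subset\N$ and every $\epsilon>0$
\begin{equation}\label{gcd}
\sum_{q,q'\in S}\frac{(q,q')}{\sqrt{qq'}}\ll_\epsilon(\#S)^{1+\epsilon}.
\end{equation}
The kernel here is positive semi-definite, since $(q,q')=\sum_{d\mid q,\,d\mid q'}\varphi(d)$.

\section{A bilinear estimate}

\begin{proposition}\label{p1}
There is $\kappa_2=\kappa_2(n)>0$ with the following property. Let the curve be $3$--regular, let $J\subset I_0$ be an interval, and let $|\alpha_q|,|\beta_q|\le1$. Let $d\ne0$ and $h\ge1$ be integers, and let $\kk,\kk'\in h^{-1}\Z^n$ satisfy $(k_i,k_i')\ne(0,0)$ for some $i\ge1$. If $|d|,h,|\kk|,|\kk'|\le N^{\kappa_2}$, then
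$$
\sum_{q,q'\le N}\alpha_q\beta_{q'}\sum_{\substack{p/q\in J\\ pq'\equiv d\ (\mathrm{mod}\ q)}}e\big((q\kk+q'\kk')\cdot\y(p/q)\big)\ll N^{2-\kappa_2}.
$$
\end{proposition}

We first prove two lemmas on sums over $\SL$ without coefficients. Related sums arise in effective equidistribution on spaces of affine lattices \cite{BrV,SV}, and the circle method has been applied to them by Str\"ombergsson, S\"odergren and Vishe. We use Weil's bound in its completed form: for $b\in\Z$, $\theta\in\R$ and any interval $\mathcal I$,
\begin{equation}\label{weil}
\sum_{t\in\mathcal I,\ (t,s)=1}e(b\bar t/s+\theta t)\ll(1+|\mathcal I|/s)(b,s)^{1/2}s^{1/2+o(1)}.
\end{equation}

\begin{lemma}\label{l3}
Let $X\in\N$ and $2\le B\le X$, and let $\mathcal T\subset[0,X]^2$ be a triangle. Suppose that some coordinate $\theta$ of $\Theta\in\R^4$ satisfies $\|s\theta\|\ge B^{15}/X$ for $1\le s\le B^{10}$. Then the sum of $e(\Theta\cdot\gamma)$ over those $\gamma\in\SL$ with both columns in $\mathcal T$ is $\ll X^{2+o(1)}/B$.
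\end{lemma}

\proof Put $S(\Theta)=\sum_{\gamma\in\SL}\exp(-\pi\|\gamma\|_2^2/X^2)e(\Theta\cdot\gamma)$. Detect $\det\gamma=1$ by integrating $e(\alpha(\det\gamma-1))$ over the Farey dissection of order $X$, with $\alpha=a/s+z$ and $|z|\le1/(sX)$. For given $s$ and $z$, the numerators $a$ that occur are those for which $\bar a$ lies in a certain interval modulo $s$. Poisson summation modulo $s$ gives
$$
S(\Theta)=\sum_{s\le X}\frac1{s^2}\int e(-z)\sum_{\kk\in\Z^4}\mathcal G(z,\Theta-\kk/s)\sum_ae\Big(-\frac{a+\bar a\det\kk}s\Big)dz .
$$
Here $\mathcal G$ is a Gaussian integral, and with $t=zX^2$
$$
|\mathcal G(z,\Xi)|=\frac{X^4}{1+t^2}\exp\Big(-\frac{\pi X^2\|\Xi\|_2^2}{1+t^2}\Big).
$$
By (\ref{weil}) the sum over $a$ is $\ll s^{1/2+o(1)}$. Since $1+t^2\le2X^2/s^2$, the exponentials sum over $\kk$ to $O(\exp(-X^2\|s\theta\|^2/(s^2(1+t^2))))$. Integrating over $t$ yields, for every $\Theta$,
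\begin{equation}\label{lin}
S(\Theta)\ll X^{2+o(1)}\sum_{s\le X}s^{-3/2}\big(1+X\|s\theta\|/s\big)^{-1}.
\end{equation}

Now smooth the indicator function of $\mathcal T$ at scale $X/B$. A primitive column $\mathbf c$ has $O(X/|\mathbf c|)$ completions of size $O(X)$, so this costs $O(X^2B^{-1}\log X)$. Write the smoothed weight as $\exp(-\pi\|\gamma\|_2^2/X^2)\int w(\Xi)e(\Xi\cdot\gamma)\,d\Xi$. Then $\int|w|\ll B^4$, and the range $|\Xi|>B^2/X$ contributes $O(1/B)$ to $\int|w|$. In the remaining range, (\ref{lin}) and the hypothesis give $S(\Theta+\Xi)\ll X^{2+o(1)}B^{-5}$. \qed

\begin{lemma}\label{l4}
Let $Y\ge1$, and let $G_1,G_2$ be $C^2$ functions on an interval $\mathcal Z\subset[0,1]$ with $|G_i'|,|G_i''|\le Y$. Suppose that one of them, $G$, satisfies $|G''|\ge1/Y$. Then
$$
\sum_{\substack{at-bs=1,\ a/s\in\mathcal Z\\ 1\le s,t\le N}}e\big(sG_1(a/s)+tG_2(a/s)\big)\ll Y^2N^{2-1/600}.
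$$
\end{lemma}

\proof Put $Z=\lfloor N^{1/3}\rfloor$ and $H=N^{1/500}$. There are $O(NZ)$ terms with $\min(s,t)\le Z$. For any other term, $[b/t,a/s]$ lies between consecutive Farey fractions $b_0/t_0<a_0/s_0$ of order $Z$. Equivalently,
$$
\begin{pmatrix}a&b\\ s&t\end{pmatrix}=\begin{pmatrix}a_0&b_0\\ s_0&t_0\end{pmatrix}\gamma,
$$
where $\gamma\in\SL$ has both columns in the triangle $\{x,y>0,\ s_0x+t_0y\le N\}$. The number of terms belonging to this Farey arc is $\ll N^2/(s_0t_0)$, that is, $N^2$ times its length.

Discard the arcs with $\min(s_0,t_0)\le Z/H$ and those containing an endpoint of $\mathcal Z$. Their total length is $O(1/H)$. Discard also the arcs for which $\|js_0G(a_0/s_0)\|<N^{-1/2}$ for some $1\le j\le H^{30}$. For given $j$ and $s_0$, the Erd\H os--Tur\'an inequality and (\ref{vdc}) with $r=2$ show that there are $O(Y^2j^{1/2}Z^{2/3})$ such $a_0$. So these arcs have total length $\ll Y^2H^{46}Z^{-1/3}\ll Y^2/H$.

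On a remaining arc, replace each $G_i$ by its tangent line at $z_0=a_0/s_0$ and use $ta/s=b+1/s$. Up to an error $O(YH^2N^{-1/3})$, the phase becomes
$$
sG_1(z_0)+(a-sz_0)G_1'(z_0)+tG_2(z_0)+(b-tz_0)G_2'(z_0).
$$
This is a linear form in $\gamma$, in which the entries of the top row have coefficients $s_0G_1(z_0)$ and $s_0G_2(z_0)$. Apply Lemma \ref{l3} with $X=\lceil NH/Z\rceil$ and $B=H^3$. Summing over at most $Z^2$ arcs gives $N^{2+o(1)}/H$. \qed

\noindent{\em Proof of Proposition \ref{p1}.} Put $L=N^{40\kappa_2}$ and $M=L^{1/5}$. Below, $C$ denotes constants depending only on $n$.

\step{Step 1. Reduction to Kloosterman fractions.} The number $d_0=(q,q')$ divides $d$. Write $q=d_0u$, $q'=d_0v$ and $d=d_0d_1$. Then $p/q=(d_1\bar v/u+j)/d_0$ with $j\ll|d|$. Fix $d_0$ and $j$, at the cost of a factor $O(d^2)$. After renaming the coefficients, it suffices to prove that
\begin{equation}\label{T}
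T:=\sum_{N/M<u,v\le N}\alpha_u\beta_v\Phi(u,v)\ll N^{2+o(1)}M^{-1/2}.
\end{equation}
Here $\Phi(u,v)=e(uF_1(\bar v/u)+vF_2(\bar v/u))$ if $(u,v)=1$ and $\bar v/u$ lies in a certain interval $J^*\subset[0,1)$, and $\Phi(u,v)=0$ otherwise. We have $F_1(x)=d_0\kk\cdot\y((d_1x+j)/d_0)$, and $F_2$ is defined likewise with $\kk'$. Extend both periodically to $J^*+\Z$. Their first three derivatives are $O(L^C)$.

Put $F=F_1$ if $k_i\ne0$ for some $i\ge1$. Otherwise $F_1''=0$, and we put $F=F_2$. By (\ref{sub}), for every $b\in\R$
\begin{equation}\label{subF}
\{x\in J^*:|F''(x)-b|\le L^{-5m}\}\ \text{ is a union of $O(1)$ intervals of length }O(L^{-2}).
\end{equation}

\step{Step 2. Amplification.} Let $\mathcal L$ be the set of primes in $(L,2L]$. For each $u$,
$$
\sum_v\beta_v\Phi(u,v)=\frac1{\#\mathcal L}\sum_{t\bmod u}\ \sum_{\ell\in\mathcal L}\ \sum_{v:\ \ell v\equiv t\ (\mathrm{mod}\ u)}\beta_v\Phi(u,v).
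$$
The Cauchy--Schwarz inequality in $(u,t)$ gives
$$
|T|^2\le\frac{N^2}{(\#\mathcal L)^2}\sum_{\ell_0,\ell,v,v'}\beta_v\overline{\beta_{v'}}\sum_{u\mid\ell_0v-\ell v'}\Phi(u,v)\overline{\Phi(u,v')} .
$$
There are $O(LN^2)$ terms with $\ell_0v=\ell v'$. By the divisor bound there are at most $N^{2+o(1)}L^2/M$ further terms with $(\ell_0v,\ell v')>M$. Remove all these and apply the Cauchy--Schwarz inequality in $(\ell_0,v,v')$. Then (\ref{T}) follows from the bound
\begin{equation}\label{S}
\sum\Phi(u_1,v)\overline{\Phi(u_1,v')}\,\overline{\Phi(u_2,v)}\Phi(u_2,v')\ll N^{2+o(1)}L^2M^3 .
\end{equation}
The sum is over $\ell_0,\ell_1,\ell_2\in\mathcal L$ and $v,v',u_1,u_2\in(N/M,N]$ with $(\ell_0v,\ell_iv')\le M$ and $u_i\mid\ell_0v-\ell_iv'$ for $i=1,2$. It has at most $N^{2+o(1)}L^3$ terms. At most $N^{2+o(1)}L^2$ of them have $\ell_1=\ell_2$, so we assume that $\ell_1\ne\ell_2$.

\step{Step 3. A common parameter for the four fractions.} Put $g=(v,v')\le M$, $v=gw$ and $v'=gw'$. The term vanishes unless $(u_1u_2,g)=1$. In that case $\ell_0w-\ell_iw'=r_iu_i$ with $0<|r_i|\le2LM$. Fix $g,\ell_0,\ell_1,\ell_2,r_1,r_2$, and let $W$ be the absolute value of their product. The three primes are distinct, and $\ell_i\nmid r_i$. The integers
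$$
s:=\ell_0w,\qquad t:=\ell_1\ell_2w'
$$
are coprime, and $v,v',u_1,u_2$ are linear forms in them. In particular $u_1=(s-t/\ell_2)/r_1$. Choose $a,b$ with $at-bs=1$ and $z:=a/s\in[0,1)$.

Suppose in general that $s=m_1u+m_3w$ and $t=m_2u+m_4w$ in integers, and put $\Delta=m_1m_4-m_2m_3$. Then $a^*=am_4-bm_3$ is an inverse of $w$ modulo $u$, and $a^*/u=\Delta z+m_3/(su)$. An inverse of $gw$ is $(a^*+ju)/g$, where $j$ is chosen to make this an integer. We apply this to the pairs $(u_1,w)$, $(u_1,w')$, $(u_2,w)$, $(u_2,w')$, using
$$
t=\ell_2(\ell_0w-r_1u_1)=\ell_1(\ell_0w-r_2u_2),\qquad s=r_iu_i+\ell_iw' .
$$
It follows that, modulo $1$ and up to $O(L^CN^{-2})$, the four fractions in (\ref{S}) are
$$
x_\nu=\frac{\Delta_\nu z+j_\nu}g,\qquad(\Delta_1,\dots,\Delta_4)=(\ell_0\ell_2r_1,\ \ell_1\ell_2r_1,\ \ell_0\ell_1r_2,\ \ell_1\ell_2r_2).
$$
Here $\mathbf j=(j_\nu)\in(\Z/g\Z)^4$ depends only on $(a,b,s,t)$ modulo $W$. Note that $\ell_1$ divides $\Delta_2,\Delta_3,\Delta_4$ but not $\Delta_1$.

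Fix $\mathbf j$. When all the $x_\nu$ lie in $J^*+\Z$, substituting them in the phase of (\ref{S}) gives an expression $sG_1(z)+tG_2(z)$. The part involving $x_1$ is $u_1F_1(x_1)+vF_2(x_1)$. Put $G=G_2$ if $F=F_1$, and $G=G_1$ otherwise. Then
\begin{equation}\label{G2}
G''(z)=AF''(x_1)+(\text{a function of }x_2,x_3,x_4\text{ modulo }1),
\end{equation}
where $A$ is $-\Delta_1^2/(g^2\ell_2r_1)$ or $\Delta_1^2/(g\ell_0)$. In either case $|A|\ge1$.

\step{Step 4. Degenerate values of $z$.} Let $\mathcal B$ be the set of $z\in\R/\Z$ such that, for some $\mathbf j$, the function $G$ is defined at $z$ and $|G''(z)|\le L^{-5m}$. Let $z$ run over a coset of $\ell_1^{-1}\Z$ and let $\mathbf j$ vary. Modulo $1$, the triple $(x_2,x_3,x_4)$ takes $g^3$ values, while $x_1$ runs over $g\ell_1$ equally spaced points and determines $z$. By (\ref{subF}) and (\ref{G2}), the coset contains $O(g^3)$ points of $\mathcal B$. Hence $|\mathcal B|\ll M^3/L$.

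Cut $[0,1)$ into about $L^C$ equal intervals, with $C$ large. Call an interval {\em bad} if it is contained in $\mathcal B$, or if it comes within $1/N$ of a point where, for some $\mathbf j$, one of the $x_\nu$ is an endpoint of $J^*$ modulo $1$. There are $O(L^4)$ such points, so the bad intervals have total length $\ll M^3/L$.

For fixed $s$, the variable $t$ runs over the integers coprime to $s$ in an interval, subject to congruences modulo $W$. By (\ref{weil}) and the Erd\H os--Tur\'an inequality, each interval contains its proportional share of the points $z=\bar t/s$, up to $O(L^CN^{1/2+o(1)})$. Summing over $s$ and all the fixed parameters, the number of terms of (\ref{S}) with $z$ in a bad interval is therefore
$$
\ll N^{2+o(1)}L^3\cdot M^3/L+L^CN^{3/2+o(1)} .
$$

\step{Step 5. The remaining values of $z$.} Fix an interval that is not bad, and fix the class of $(a,b,s,t)$ modulo $W$. Either all the corresponding terms vanish, or they equal $e(sG_1(z)+tG_2(z))+O(L^C/N)$. In the latter case $|G''|\ge\frac12L^{-5m}$ on the interval, because the interval is short and contains a point outside $\mathcal B$.

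Detect the ranges of $v,v',u_1,u_2$ by Fourier integrals, at a cost of $O(\log^4N)$, and detect the class by additive characters. Since $a=sz$ and $b=tz-1/s$, this only adds affine functions of bounded slope to $G_1$ and $G_2$, up to a negligible error. By Lemma \ref{l4}, all such terms together contribute $O(L^CN^{2-1/700})$. This proves (\ref{S}) if $\kappa_2$ is small enough. \qed

\section{Proofs of Theorems \ref{t1} and \ref{t3}}

A {\em box} is a tuple $\omega=(q;\delta_0,\dots,\delta_m)$ with $q\in\N$ and $\delta_i\in\{\frac12,\frac14,\dots\}$. Its {\em shape} is $(\delta_0,\dots,\delta_m)$ and its {\em volume} is $V=\delta_0\cdots\delta_m$. We put $\eta_i:=\delta_i/\rho_q$ and $\delta_*:=\delta_1\cdots\delta_m$.

\begin{proposition}\label{p2}
There are $R$ and $\ve>0$, depending only on $n$, with the following property. Let the curve be $R$--regular, let $0<\ve'<\ve$, and let $\Omega$ be a set of boxes with
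$$
\delta_0^{\ve}\le\delta_i\le\delta_0^{\ve'}\qquad(1\le i\le m).
$$
Suppose that on $\Omega$ the volume depends only on $q$ and tends to $0$, and that $\sum_\Omega V=\infty$. Then for almost every $x\in I_0$ there are infinitely many $\omega\in\Omega$ with $\|qy_i(x)\|'\le\eta_i$ for $0\le i\le m$.
\end{proposition}

\noindent{\em Deduction of Theorem \ref{t1}.} When $\psi(q)>0$, let $V_q$ be a power of two between $\frac14\rho_q^n\psi(q)$ and $\frac12\rho_q^n\psi(q)$. Then $\sum V_q\log^m(1/V_q)=\infty$. We may assume that $V_q\to0$. Otherwise we keep only a sequence $q_j$ on which $V_q$ is bounded below, and reduce $V_{q_j}$ to order $1/j$.

For large $q$, take all boxes of volume $V_q$ with $V_q^{\ve/2}\le\delta_i\le V_q^{\ve/4}$ for $i\ge1$. There are $\gg\log^m(1/V_q)$ of them. They satisfy $V_q\le\delta_0\le V_q^{1/2}$, so Proposition \ref{p2} applies with $\ve'=\ve/4$. Since $\prod\eta_i<\psi(q)$, almost every point of an $R$--regular curve lies in $\cD_n(\psi)$. Now apply Lemma \ref{l1}. \qed

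\noindent{\em Deduction of Theorem \ref{t3}.} No $W_r$ vanishes identically, so the curve is locally $R$--regular outside a discrete set. Let $v_i\le\ve/4$ for $i\ge1$. For divergence, assume as above that $\Psi(q)\to0$, and apply Proposition \ref{p2} with $\frac14\Psi(q)^{v_i}\le\delta_i\le\frac12\Psi(q)^{v_i}$. For convergence, assume that $\Psi(q)\ge q^{-1-\ve}$, and use (\ref{first}) below together with the Borel--Cantelli lemma. \qed

The rest of this section proves Proposition \ref{p2}. Put
$$
\kappa=\frac{\min(\kappa_1,\kappa_2)}{10},\qquad c=\frac\kappa{200n^2},\qquad\tau=\frac{c\kappa}{10},\qquad\theta=\frac1{50m},\qquad R=\Big\lceil\frac{40}{\tau\theta}\Big\rceil .
$$
The number $\ve$ is taken sufficiently small in terms of these.

\subsection{The first and second moments}

\step{Step 1. Reductions.} There are $O(\log^m(1/V))$ boxes with a given $q$. So those with $V<q^{-1-\ve}$ have finite total volume, and we discard them. We may also discard any finite set of boxes, so $q$ is always large. Passing to a subset of $\Omega$, we assume one of the following:
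$$
\text{\em the thick case: }\ \delta_0>q^{-c}\ \text{ on }\Omega;\qquad\qquad\text{\em the thin case: }\ \delta_0\le q^{-c}\ \text{ on }\Omega .
$$

Fix an interval $I$ whose concentric dilate $3I$ lies in $I_0$, and put $c_0=|I|/40$. Constants implied by $\ll$ may depend on $\ve'$ but not on $I$. The symbols $o(\cdot)$ and $O_I(\cdot)$ may depend on $I$. Define
$$
G_q:=\{x\in I:\|sx\|\ge c_0s^{-2}\text{ for all }1\le s\le q^\kappa\},
$$
$$
F_\omega(x):=\mathbf 1_{G_q}(x)\prod_{i=0}^m\#\{p:(p,q)=1,\ |qy_i(x)-p|\le\eta_i\}.
$$
Primed symbols refer to a second box $\omega'$, and we abbreviate $F_\omega,F_{\omega'}$ to $F,F'$. Sums over boxes are restricted to $q,q'\le X$, and $\Sigma$ denotes $\sum V$. We shall show that, as $X\to\infty$,
\begin{equation}\label{goal}
\int F\ge|I|V\qquad\text{and}\qquad\sum_{\omega,\omega'}\int FF'\ll|I|\Sigma^2+o(\Sigma^2).
\end{equation}
By the Cauchy--Schwarz inequality, the supports of the $F_\omega$ then cover a subset of $I$ of measure $\gg|I|$. This stays true after any finite set of boxes is discarded. The proposition follows from the Lebesgue density theorem.

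\step{Step 2. The first moment.} Let $h=(q,P(q))$. Define $F^+\ge F$ by omitting $\mathbf 1_{G_q}$ and requiring only $(p,h)=1$. Split the numerators into classes modulo $h$, and apply Lemma \ref{l2} at scale $q/h$. In view of (\ref{sieve}), for every interval $J\subset I_0$
\begin{equation}\label{first}
\int_JF^+=(2^n+o(1))V\big(|J|+O(q^{-9\kappa})\big).
\end{equation}
The set $I\setminus G_q$ consists of $O(q^{2\kappa})$ intervals of total length at most $|I|/10$. Hence $\int_{G_q}F^+\ge2|I|V$.

It remains to remove the terms in which some numerator is divisible by a prime $\ell\mid q$ with $\ell\nmid h$. If $\ell\le q^{\kappa/n}$, the same argument modulo $h\ell$ bounds their integral by $O(V/\ell)$. By (\ref{sieve}) these bounds sum to $o(V)$. There are $O(1)$ larger primes. For each of them, since $y_i'\ne0$, the point $x$ is confined to $O(q/\ell)$ intervals of length $q^{-1+o(1)}$. The integral is then at most $\delta_0q^{o(1)}/\ell=o(V)$. This proves the first part of (\ref{goal}).

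\step{Step 3. Distant denominators.} Given two boxes, let $g=(q,q')$, and let $Q$ be the least power of two with $Q\ge\max(q,q')$. Suppose that $q\le Q^\kappa$. The function $F$ is a step function with $O(q^2)$ steps and is bounded by $q$. Applying (\ref{first}) to $\omega'$ on each step gives
$$
\int FF'\ll V'\Big(\int F+q^3Q^{-9\kappa}\Big)\ll|I|VV' .
$$
From now on we assume that $q,q'>Q^\kappa$ and that $FF'$ is not identically zero. Considering a point where $FF'\neq0$, we see that for all integers $a,a'$
\begin{equation}\label{gen}
|a|\eta_0'+|a'|\eta_0\ge c_0|aq'-a'q|^{-2}\qquad\text{whenever}\qquad0<|aq'-a'q|\le Q^{\kappa/2}.
\end{equation}

\step{Step 4. Two negligible sums.} Put
$$
\Gamma:=\frac g{\sqrt{qq'}}\,(VV')^{1/2}(\delta_0\delta_0')^{\ve'/3}.
$$
There are at most $\Sigma/V$ boxes of a given shape, and $V\ge\delta_0^2$. By (\ref{gcd}) with $\epsilon=\ve'/4$ and positive semi-definiteness,
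\begin{equation}\label{Gam}
\sum_{\omega,\omega'}\Gamma\ll\Sigma^{1+\ve'/4}\Big(\sum_{\rm shapes}\delta_0^{\ve'/12}\Big)^2=o(\Sigma^2).
\end{equation}
If $q=q'$ then $V=V'$, so $\prod_i\min(\delta_i,\delta_i')=V\prod_i\min(\delta_i/\delta_i',\delta_i'/\delta_i)^{1/2}$. Hence
\begin{equation}\label{diag}
\sum_{\omega,\omega':\ q=q'}\ \prod_{i=0}^m\min(\delta_i,\delta_i')\ll\Sigma .
\end{equation}

\step{Step 5. Trigonometric majorants.} Fix a Schwartz function $\chi\ge0$ with $\chi\ge1$ on $[-2,2]$ and with $\hat\chi$ supported in $[-1,1]$. For a square-free $h$ put
$$
T_i(t):=\sum_{(p,q,h)=1}\chi\Big(\frac{t-p}{\eta_i}\Big)=\sum_{|k|\le h/\eta_i}\hat T_i(k)\,e(kt/h),
$$
and define $T_i'$ similarly. We always choose $h$ so that the conditions $(p,q,h)=1$ and $(p',q',h)=1$ have densities $\ll\rho_q$ and $\ll\rho_{q'}$. Then $|\hat T_i(k)|\le\hat T_i(0)\ll\delta_i$, and likewise for $T_i'$.

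\subsection{The thick case}

Here $\eta_i,\eta_i'\ge Q^{-c}$ and $VV'\ge Q^{-4c}$. Call the pair {\em resonant} if there are integers $a,a'$, not both zero, with $|a|,|a'|,|aq'-a'q|\le Q^{\kappa/4}$. Since $q,q'>Q^\kappa$, any two such pairs $(a,a')$ are proportional, and we may take $a,a'$ positive and coprime. Put
$$
s:=aq'-a'q,\qquad A:=aa',\qquad\Delta_i:=a\eta_i'+a'\eta_i\ge\Delta_0 .
$$
Take $h=P(Q)$, with two changes for resonant pairs. If $s\ne0$, omit the primes that divide $s$ but not $P(|s|)$; by (\ref{sieve}) this changes the densities by a bounded factor. If $s=0$ and $A\le Q^{4c}$, include all the primes dividing $A$. In every case $h\le Q^{5c}$.

Bound $FF'$ by $\mathbf 1_I\prod_{i=0}^mT_i(qy_i)T_i'(q'y_i)$ and expand. There are $O(Q^{12nc})$ terms, with frequencies $(k_iq+k_i'q')/h$ and $|k_i|,|k_i'|\le Q^{6c}$. By (\ref{decay}), the terms in which some $|k_iq+k_i'q'|$ exceeds $Q^{\kappa/4}$ contribute $O(Q^{-5c})=o(VV')$ in total, even in absolute value. For a non-resonant pair only the constant term remains, and so $\int FF'\ll|I|VV'$. For a resonant pair the remaining terms satisfy $k_ia+k_i'a'=0$ for every $i$. Therefore
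$$
\int FF'\le\int_I\prod_{i=0}^mw_i(y_i(x))\,dx+o(VV'),
$$
where $w_i(y)$ is the mean value over $t\in\R$ of $T_i(qy+at)T_i'(q'y+a't)$.

Group the numerators according to $r=ap'-a'p$. The solutions for a given $r$ form a progression with difference $(a,a')$. Let $\sigma(r)$ be the density in this progression of the solutions with $(p,q,h)=(p',q',h)=1$. Since $a(q'y+a't-p')-a'(qy+at-p)=sy-r$, we obtain
\begin{equation}\label{w}
w_i(y)\ll\frac{\eta_i\eta_i'}{\Delta_i}\sum_{r\in\Z}\sigma(r)\Big(1+\frac{|sy-r|}{\Delta_i}\Big)^{-2}.
\end{equation}
The function $\sigma$ is a product of local factors at the primes dividing $(qq',h)$, and its mean is $\ll\rho_q\rho_{q'}$. In particular,
\begin{equation}\label{wide}
w_i\ll\delta_i\delta_i'\qquad\text{if $\Delta_i$ is at least the period of }\sigma .
\end{equation}

\step{Case (a): $s\ne0$.} If $\ell\mid q$ and $\ell\nmid s$, then $\ell\nmid aq'$, so the local factor at $\ell$ is constant. The same holds with $q'$ in place of $q$. Thus $\sigma$ has period $h_s=(h,s)$, which divides $P(|s|)$. By (\ref{gen}), $\Delta_0\ge c_0s^{-2}$. For $i\ge1$ we have $a\eta_i'\ge(a\eta_0')^\ve$ and $a'\eta_i\ge(a'\eta_0)^\ve$, so $\Delta_i\ge(\Delta_0/2)^\ve$.

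Split (\ref{w}) into classes modulo $h_s$ and into dyadic ranges of $|sy-r|/\Delta_i$. Lemma \ref{l2} at scale $|s|/h_s$ gives
$$
\int_I\prod_iw_i(y_i(x))\,dx\ll VV'\big(|I|+O_I(|s|^{-\kappa})\big).
$$
This is $\ll|I|VV'$ once $|s|$ exceeds some $s_1=s_1(I)$. If $|s|\le s_1<\Delta_0$, the same bound follows from (\ref{wide}).

There remain the pairs with $|s|,\Delta_0\le s_1$, each contributing $O_I(VV')$. By symmetry let $\delta_0'\le\delta_0$, so that $a,a'\le s_1/\delta_0'$. For given $q$, $s$ and $a$, the condition $a\mid a'q+s$ confines $a'$ to at most $|s|$ classes modulo $a$. Hence, given $\omega$ and the shape of $\omega'$, there are $O_I(\delta_0'^{-1}\log(1/\delta_0'))$ choices of $q'$. Since $\sum_{\rm shapes}\delta_*'\log(1/\delta_0')$ converges, these pairs contribute $O_I(\Sigma)$ altogether.

\step{Case (b): $s=0$.} Now $a=q/g$, $a'=q'/g$ and $\Delta_0\ge(A\delta_0\delta_0')^{1/2}$. If $A>Q^{4c}$, then $\Delta_0\ge h$ and (\ref{wide}) applies.

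Otherwise we compute the local factors, as in \cite{PV}. Divided by its mean, the factor at a prime $\ell\mid A$ is $0$ if $\ell\mid r$, and $\ell/(\ell-1)$ if not. Every other relevant prime divides $g$. There the normalized factor is $\ell/(\ell-1)$ if $\ell\mid r$, and at most $1$ if not. Thus $\sigma(r)=0$ unless $(r,A)=1$, and
$$
\sigma(r)\ll\rho_q\rho_{q'}\frac A{\varphi(A)}\frac{|r|}{\varphi(|r|)}\qquad(r\ne0).
$$
If $A=1$, then $q=q'$ and $\sigma(0)\ll\rho_q$. So $w_i\ll\min(\delta_i,\delta_i')$, and we use (\ref{diag}).

Let $A>1$. Writing $r/\varphi(r)=\sum_{d\mid r}\mu^2(d)/\varphi(d)$, we find for $Y\ge1$ that
$$
\sum_{r\le Y,\ (r,A)=1}\frac r{\varphi(r)}\ll\frac{\varphi(A)}AY+A^{o(1)}\log2Y .
$$
Hence (\ref{w}) gives $w_i\ll\delta_i\delta_i'\big(1+A^{o(1)}\min(1,\Delta_0^{-1/2})\big)$, and so
$$
\prod_iw_i\ll VV'(1+E),\qquad E:=A^{\ve'/24}\Delta_0^{-1/2}.
$$
If $E>1$, then $A<(\delta_0\delta_0')^{-2}$, and therefore $E\le E^2\le A^{-1/2}(\delta_0\delta_0')^{-1/2-\ve'/6}$. It follows that $VV'E\le\Gamma$. In view of (\ref{Gam}), this proves (\ref{goal}) in the thick case.

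\subsection{The thin case}

Here $\eta_0,\eta_0'\le Q^{-5\tau}$, and all the $\eta_i,\eta_i'$ tend to zero. So $F$ and $F'$ are indicator functions. If $q=q'$, Lemma \ref{l2} gives $\int FF'\ll\prod_i\min(\delta_i,\delta_i')$ as in (\ref{first}), and we use (\ref{diag}).

Let $q\ne q'$, and order the pair so that $\eta_0/q\le\eta_0'/q'$. Put $D=q\eta_0'$ and $h=P(Q)$. If $FF'(x)\ne0$, then $x$ lies within $\eta_0/q$ of a reduced fraction $p/q$ and within $\eta_0'/q'$ of a reduced fraction $p'/q'$. These fractions are distinct. Replacing $x$ by $p/q$ changes $qf_i$ and $q'f_i$ by $o(\eta_i)$ and $o(\eta_i')$. Hence
\begin{equation}\label{disc}
\int FF'\le\frac{2\eta_0}q\sum_{p,p'}\ \prod_{i=1}^mT_i\big(qf_i(p/q)\big)\,T_i'\big(q'f_i(p/q)\big),
\end{equation}
where the sum is subject to
$$
p/q\in2I,\qquad(p,q,h)=(p',q',h)=1,\qquad0<|pq'-p'q|\le2D .
$$
The product expands into $O(Q^{6m\ve})$ terms of the form $O(\delta_*\delta_*')\,e(\xi\cdot\f(p/q))$. Here $\xi=(q\kk+q'\kk')/h$ with $\kk,\kk'\in\Z^m$ of norm at most $Q^{3\ve}$. The term with $\kk=\kk'=0$ is the {\em main term}. It will be bounded by means of
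$$
U_\omega(x):=\#\{p:(p,q,P(q))=1,\ |qx-p|\le100\eta_0\}.
$$

\step{Case (a): $D+g\ge Q^c$.} Replace the condition on $pq'-p'q$ by the weight
$$
\max\{0,\,2-|pq'-p'q|/(2D)\},
$$
and let $B(p)$ be the resulting total weight of $p\in\Z$, including the coprimality conditions. The main term is then $\ll\delta_*\delta_*'\int_{3I}UU'$.

Every other term has $Q^\tau\le|\xi|\le Q^2$. To see the lower bound, choose $i$ with $(k_i,k_i')\ne(0,0)$ and put $s=k_iq+k_i'q'$. At a point where $FF'\ne0$ we have $|sx-k_ip-k_i'p'|\le2Q^{3\ve-5\tau}$. If $s=0$, this forces $p/q=p'/q'$, which is impossible. So $s\ne0$, and (\ref{gen}) gives $|s|>Q^{2\tau}$.

Put $L_2=Q^{\tau/4}$ and $L_1=L_2^{\theta/4}$. We claim that there are $L\in\{L_1,L_2\}$ and integers $a,a'$ with
\begin{equation}\label{shift}
\tfrac12L^{-1-\theta}\le a/q\le3/L,\qquad|aq'-a'q|\le D/L .
\end{equation}
If $g\ge Q^c/2$, take $L=L_2$ and $(a,a')=\lfloor g/L\rfloor(q/g,q'/g)$. Otherwise $D\ge Q^c/2$. Consider the lattice of points $(a/q,(aq'-a'q)/D)$. It has covolume $1/D$; let $\lambda_1\le\lambda_2$ be its successive minima.

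If $\lambda_2\le1/L_1$, there is a lattice point within $1/L_1$ of $(2/L_1,0)$, and (\ref{shift}) holds with $L=L_1$. If not, then $\lambda_1<L_1/D\le1/L_2$. Let $(a,a')$ give a shortest vector, and put $s=aq'-a'q$. Suppose that $|a|/q<L_1^{-4}\lambda_1$. Then $0<|s|=D\lambda_1<L_1$, and
$$
|a|\eta_0'\le L_1^{-3},\qquad|a'|\eta_0\le|a|\eta_0'+L_1/q\le2L_1^{-3}.
$$
This contradicts (\ref{gen}). So $|a|/q\ge L_2^{-\theta}\lambda_1$, and a suitable multiple of the shortest vector satisfies (\ref{shift}) with $L=L_2$.

Now average over the shifts $p\mapsto p+tha$ with $0\le t<H:=\lfloor L^{1-\theta}\rfloor$. Together with $p'\mapsto p'+tha'$, they preserve the coprimality conditions. They change $B(p)$ by $O(hL^{-\theta})$, and only when $\|pq'/q\|\le5\eta_0'$. There are $O(D+g)$ such $p$ in any range of length $O(q)$. With $\beta=ha/q$ we therefore have
$$
\sum_{p/q\in2I}B(p)\,e(\xi\cdot\f(p/q))\ll(D+g)\Big(hL^{-\theta}+\sup_x\frac1H\Big|\sum_{\substack{0\le t<H\\ x+t\beta\in2I}}e(\xi\cdot\f(x+t\beta))\Big|\Big).
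$$

Let $r$ be minimal with $|\xi|\beta^r\le L^{-1/2}$. Since $L^4\le|\xi|\le Q^2$, we have $2\le r<R$. Remove the set (\ref{sub}) with $b=0$ and $\lambda=L^{-3m\theta}$. As $H\beta\gg L^{-2\theta}$, this removes $O(HL^{-\theta})$ values of $t$. On the rest apply (\ref{vdc}) with $\alpha\ll L^{3m\theta}$ and $L^{-8/5}\ll\lambda\le L^{-1/2}$. This gives $O(HL^{-1/(8K)})$, where $K=2^{r-1}$.

So the sum over $p$ is $\ll(D+g)Q^{-2\kappa_3}$ for some $\kappa_3=\kappa_3(n)>0$ that does not depend on $\ve$. Take $6m\ve\le\kappa_3$. The terms other than the main term then contribute
$$
\ll Q^{-\kappa_3}\delta_*\delta_*'\,\frac{\eta_0}q(D+g)=o(VV'+\Gamma).
$$

\step{Case (b): $D+g<Q^c$.} Now $q'\eta_0\le q\eta_0'<Q^c$, while $\eta_0\ge q^{-1-\ve}$ and $\eta_0'\ge q'^{-1-\ve}$. Thus $qq'\gg Q^{2-2c}$ and $\eta_0/q\ll Q^{3c-2}$.

Divide the boxes into classes according to their shape and the dyadic ranges $(2^{j-1},2^j]$ containing $q$ and $\rho_q$. Fix an ordered pair of classes that contains a pair of the present type. Then $Q$ and $h$ are fixed. In (\ref{disc}) replace $2D$ by its maximum over the two classes, which is $O(Q^c)$. Since all terms are non-negative, we may then sum the right hand side over {\em all} pairs from these classes. For each pair the main term is again $\ll\delta_*\delta_*'\int_{3I}UU'$.

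For the other terms fix $\kk$, $\kk'$ and $d=pq'-p'q\ne0$. Expand the two coprimality conditions in additive characters modulo $h$. The coefficients depend only on $q$ and only on $q'$ respectively, as do those of $T_i$ and $T_i'$. Moreover
$$
e\Big(\frac{jp+j'p'}h\Big)=e\Big(\frac{jq+j'q'}h\cdot\frac pq\Big)\,e\Big(-\frac{j'd}{hq}\Big).
$$
We therefore obtain $O(Q^{2c})$ sums of the kind in Proposition \ref{p1}, with $N=Q$. Their total contribution is $\ll Q^{3c-2}Q^{2c}Q^{2-\kappa_2}\le Q^{-\kappa_2/2}$. There are $(\log Q)^{O(1)}$ pairs of classes for each $Q$, so these errors sum to $O(1)$.

\step{The main terms.} In both cases together, they total $\ll\int_{3I}Z^2$, where $Z:=\sum_\omega\delta_*U_\omega$. This function has period $1$ and mean $\ll\Sigma$. Summing over the possible differences of the centres gives the familiar estimate
$$
\int_0^1\cN(ux;\eta)\,\cN(vx;\eta')\,dx=4\eta\eta'+O\big((u,v)\min(\eta/u,\eta'/v)\big).
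$$
By M\"obius inversion, $U_\omega(x)=\sum_{b\mid(q,P(q))}\mu(b)\cN(qx/b;100\eta_0/b)$. Hence the covariance of $\delta_*U$ and $\delta_*'U'$ is
$$
\ll(qq')^{o(1)}\,\delta_*\delta_*'\,g\,\big(\delta_0\delta_0'/(qq')\big)^{1/2}\ll\Gamma,
$$
where the last step uses $\delta_0\le q^{-c}$ and $\delta_0'\le q'^{-c}$. By (\ref{Gam}), the variance of $Z$ is $o(\Sigma^2)$. So $\int_{3I}Z^2\ll|I|\Sigma^2+o(\Sigma^2)$. This proves (\ref{goal}), and with it Proposition \ref{p2}. \qed

\section{Proof of Theorem \ref{t2}}

The divergence half is contained in Theorem \ref{t1}, so assume that $\Sigma_2(\psi)<\infty$. It suffices to consider a smooth arc $\y(x)=(x,f(x))$, $x\in I_0$, with $f'f''\ne0$, and points $x$ in a compact interval $I$ in the interior of $I_0$. Fix a smooth $w\ge0$, supported in the interior of $I_0$, with $w\ge1$ near $I$. If $\xi=(\xi_0,\xi_1)$ is normal to the arc at $\y(x)$, put $H(\xi):=\xi\cdot\y(x)$.

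We need a spacing estimate for the values of $H$. Its proof uses projective duality, in the spirit of Huang \cite{Hua}.

\begin{lemma}\label{l5}
Consider the vectors $\kk\in\Z^2$ with $K\le k_1\le2K$ that are normal to the arc over the support of $w$. The number of pairs of these with $\|H(\kk)-H(\kk')\|\le K^{-6/5}$ is $\ll K^{14/5+o(1)}$.
\end{lemma}

\proof Put $J=K^{6/5}$. Using the Fej\'er kernel, the number of pairs is $\ll J^{-1}\sum_{0\le j\le J}|S_j|^2$, where $S_j=\sum_\kk W(\kk/K)e(jH(\kk))$. Here $W\ge0$ is a smooth weight supported on the vectors $t(-f'(x),1)$ with $t\asymp1$ and $x$ in the interior of $I_0$. For $j\ge1$, Poisson summation gives, with a fixed smooth weight $\widetilde W$,
$$
S_j=K^2\sum_{\mathbf p\in\Z^2}\iint\widetilde W(t,x)\,e\big(Kt\,(jf(x)+(p_0-jx)f'(x)-p_1)\big)\,dx\,dt .
$$
By integration by parts, the terms with $|\mathbf p|/j$ large or with $p_0/j\notin I_0$ total $O(1)$. In the others, the phase has a single non-degenerate critical point in $x$, namely $p_0/j$. By stationary phase the inner integral is $(Kj)^{-1/2}a(t)e(Kt(jf(p_0/j)-p_1))$, where all derivatives of $a$ are uniformly bounded. Fix $\epsilon>0$ and put $\delta=K^{\epsilon-1}$. Integrating by parts in $t$, we get
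$$
S_j\ll K^{3/2}j^{-1/2}N_j+1,\qquad N_j:=\#\{p:p/j\in I_0,\ \|jf(p/j)\|\le\delta\}.
$$
Van der Corput's classical bound is $N_j\ll\delta j+j^{2/3}$. Huxley's bound for rational points near a curve \cite{Hux} (see also \cite{VV}) is $\sum_{j\le Y}N_j\ll Y^\epsilon(\delta Y^2+Y)$. So the number of pairs is
$$
\ll\frac{K^4}J+\frac{K^3}J\sum_{j\le J}\frac{N_j^2}j\ll\frac{K^4}J+K^{2+O(\epsilon)}J^{2/3}\ll K^{14/5+O(\epsilon)}.
$$
\qed

\step{Step 1. A cover.} By symmetry we need only consider solutions with $\|qx\|'\le\|qf(x)\|'$. We may assume that $\psi(q)\ge q^{-3/2}$ for $q\ge2$, since this preserves the convergence of $\Sigma_2(\psi)$.

If $\|qf(x)\|'>1/\rho_q$, then $\|qx\|'<\rho_q\psi(q)$. Such $x$ form a set of measure $\ll\rho_q^2\psi(q)$, which is summable. Otherwise there is a power of two $\eta$ with
$$
\psi(q)^{1/2}\le\eta\le2/\rho_q,\qquad\|qf(x)\|'\le\eta,\qquad\|qx\|'\le2\psi(q)/\eta .
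$$
Let $E(q,\eta)$ be the set of these $x\in I$. By the Borel--Cantelli lemma it suffices to show that $\sum_{q,\eta}|E(q,\eta)|<\infty$.

Let $Q/2<q\le Q$, where $Q$ is a large power of two, and put $h=P(Q)$. For a suitable constant $C\ge1$,
$$
|E(q,\eta)|\ll\frac{\psi(q)}{q\eta}\sum_{(p_0p_1,q,h)=1}w(p_0/q)\,\chi\Big(\frac{qf(p_0/q)-p_1}{C\eta}\Big).
$$
Put $\nu(\xi)=\int w(x)e(\xi\cdot\y(x))\,dx$ and $K=h/\eta\le Q^{3/4+o(1)}$. Poisson summation in each class $\mathbf b$ of $(p_0,p_1)$ modulo $h$ gives
$$
|E(q,\eta)|\ll\psi(q)\Big(\rho_q^2+h^{-2}\sum_{\mathbf b}|\mathcal E_q(\mathbf b)|\Big),\qquad\mathcal E_q(\mathbf b)=\sum_{\kk\ne0,\ |k_1|\le K}c_\kk\,\nu(q\kk/h).
$$
The coefficients $c_\kk=\hat\chi(C\eta k_1/h)e(-\kk\cdot\mathbf b/h)$ are bounded and do not depend on $q$. There are $O(\log(1/(\rho_q\psi(q))))$ values of $\eta$ for each $q$. So the terms $\rho_q^2\psi(q)$ sum to $O(\Sigma_2(\psi))$.

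\step{Step 2. The error terms.} Outside a cone $|\xi_0|\ll|\xi_1|$, the function $\nu$ decays rapidly. Inside it, stationary phase gives
$$
\nu(\xi)=|\xi|^{-1/2}A(\xi)e(H(\xi))+O(|\xi|^{-3/2}).
$$
Here $A$ is bounded, homogeneous of degree $0$, and supported on the normals over the support of $w$. If $\eta\ge Q^{-1/4}$, then $\mathcal E_q\ll(h/Q)^{1/2}(1+K)^{3/2}\ll\rho_q^2$, which is acceptable.

Let $\eta<Q^{-1/4}$. Split the sum defining $\mathcal E_q$ according to the sign of $k_1$ and the dyadic range $K_1\le|k_1|<2K_1$. For bounded coefficients and real $\theta_\kk$, the Fej\'er kernel gives
$$
\sum_{q\le Q}\Big|\sum_\kk c_\kk e(q\theta_\kk)\Big|^2\ll Q\,\#\{(\kk,\kk'):\|\theta_\kk-\theta_{\kk'}\|\le1/Q\}.
$$
We use this with $\theta_\kk=H(\kk)/h$. The pairs counted satisfy $\|H(\kk)-H(\kk')\|\le h/Q\le K_1^{-6/5}$, so Lemma \ref{l5} applies. We obtain
$$
\sum_{Q/2<q\le Q}|\mathcal E_q|^2\ll Q^{o(1)}K^{9/5}.
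$$
Only those $q$ with $\psi(q)\le\eta^2$ occur, and $\sum_{q\le Q}\psi(q)\le Q^{o(1)}$ because $\Sigma_2(\psi)$ converges. By the Cauchy--Schwarz inequality,
$$
\sum_q\psi(q)|\mathcal E_q|\ll Q^{o(1)}\eta K^{9/10}\ll Q^{-1/40+o(1)}.
$$
This is summable over the $O(\log Q)$ values of $\eta$ and over the powers of two $Q$. The proof of Theorem \ref{t2} is complete. \qed

\section{Final remarks: what remains open}

We have not proved the convergence half of Problem DS for $n\ge3$. It involves boxes of every shape, and our method would need a higher dimensional form of Lemma \ref{l5}.

Nor do we prove Theorem \ref{t3} for equal weights, which is the Duffin--Schaeffer problem for ordinary simultaneous approximation on a curve. On a planar curve one expects only about $Q^{3/2}$ of the $Q^2$ pairs of denominators of size $Q$ to overlap at the critical scale. This set is too sparse for the saving in Proposition \ref{p1}.

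\begin{thebibliography}{99}
\bibitem{BL} D. Badziahin and J. Levesley, A note on simultaneous and multiplicative Diophantine approximation on planar curves, {\em Glasg. Math. J.} 49 (2007).
\bibitem{Ber} V. Beresnevich, Badly approximable points on manifolds, {\em Invent. Math.} 202 (2015).
\bibitem{BDY} V. Beresnevich, S. Datta and L. Yang, Weighted Diophantine approximation on manifolds, arXiv:2602.11045.
\bibitem{BHV} V. Beresnevich, A. Haynes and S. Velani, Multiplicative zero-one laws and metric number theory, {\em Acta Arith.} 160 (2013).
\bibitem{BV} V. Beresnevich and S. Velani, A note on simultaneous Diophantine approximation on planar curves, {\em Math. Ann.} 337 (2007).
\bibitem{BrV} T. Browning and I. Vinogradov, Effective Ratner theorem for $\mathrm{SL}(2,\R)\ltimes\R^2$ and gaps in $\sqrt n$ modulo one, {\em J. London Math. Soc.} 94 (2016).
\bibitem{CSTY} S. Chow, R. Srivastava, N. Technau and H. Yu, Rational points in hyperbolic regions and multiplicative Diophantine approximation on manifolds, arXiv:2602.11012.
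\bibitem{CYa} S. Chow and L. Yang, Effective equidistribution for multiplicative Diophantine approximation on lines, {\em Invent. Math.} 235 (2024).
\bibitem{CY} S. Chow and H. Yu, Moment transference principles and multiplicative Diophantine approximation on hypersurfaces, preprint.
\bibitem{DJ} S. Datta and S. Jana, Multiplicative Diophantine approximation on nondegenerate planar curves, arXiv:2612.20652.
\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec, Bilinear forms with Kloosterman fractions, {\em Invent. Math.} 128 (1997).
\bibitem{DH} T. Dyer and G. Harman, Sums involving common divisors, {\em J. London Math. Soc.} 34 (1986).
\bibitem{FH} L. Fr\"uhwirth and M. Hauke, The Duffin--Schaeffer conjecture for multiplicative Diophantine approximation, preprint (2024).
\bibitem{Gal} P. Gallagher, Metric simultaneous Diophantine approximation, {\em J. London Math. Soc.} 37 (1962).
\bibitem{HR} M. Hauke-Treuer and F. A. Ram\'irez, On metric multiplicative Diophantine approximation, arXiv:2611.24582.
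\bibitem{Hua} J.-J. Huang, The density of rational points near hypersurfaces, {\em Duke Math. J.} 169 (2020).
\bibitem{Hux} M. N. Huxley, {\em Area, lattice points and exponential sums}, Oxford, 1996.
\bibitem{KM} D. Kleinbock and G. Margulis, Flows on homogeneous spaces and Diophantine approximation on manifolds, {\em Ann. of Math.} 148 (1998).
\bibitem{KoM} D. Koukoulopoulos and J. Maynard, On the Duffin--Schaeffer conjecture, {\em Ann. of Math.} 192 (2020).
\bibitem{PV} A. D. Pollington and R. C. Vaughan, The $k$-dimensional Duffin and Schaeffer conjecture, {\em Mathematika} 37 (1990).
\bibitem{SV} A. Str\"ombergsson and P. Vishe, An effective equidistribution result for $\mathrm{SL}(2,\R)\ltimes(\R^2)^{\oplus k}$ and application to inhomogeneous quadratic forms, arXiv:1811.10340.
\bibitem{Tit} E. C. Titchmarsh, {\em The theory of the Riemann zeta-function}, 2nd ed., Oxford, 1986.
\bibitem{VV} R. C. Vaughan and S. Velani, Diophantine approximation on planar curves: the convergence theory, {\em Invent. Math.} 166 (2006).
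\end{thebibliography}

\end{document}
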